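# The Bost assembly map is rationally injective for every group, and the ℓ¹-Bass conjecture holds in every degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a discrete group, $\mathrm{FC}(G)$ the set of its conjugacy classes of elements of finite order, and
$$\beta: K_i^G(\underline EG)\to K_i(\ell^1G)$$
the Bost assembly map.

### Previous results

Berrick, Chatterji and Mislin [BCM] proved that if $\beta$ is rationally surjective in degree $0$, then the Hattori–Stallings trace $HS^1$ maps $K_0(\ell^1G)$ into $\bigoplus_{\mathrm{FC}(G)}\mathbb C$. This conclusion is the ℓ¹-Bass conjecture. OpenAI [O1] recently proved it for all groups, after proving the version for $\mathbb CG$ [O2].

These theorems concern traces, that is, cyclic homology in degree $0$. To my knowledge, the situation beyond traces was as follows.

* **Higher degrees.** For a length function $L$ on $G$, put
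$$\mathcal S_L(G)=\Big\{a:\sum_g|a(g)|(1+L(g))^r<\infty\text{ for all }r\Big\}.$$
The choice $L=0$ gives $\ell^1G$. There are Connes–Chern characters $\mathrm{ch}_k:K_i(\ell^1G)\to HC_k(\mathcal S_L(G))$, for $k\equiv i \pmod 2$, with values in continuous cyclic homology. The *ℓ¹ stronger Bass conjecture* of Ji, Ogle and Ramsey [JOR] says that their components at conjugacy classes of infinite order vanish. It was proved in [JOR] for certain relatively hyperbolic groups, and under the hypothesis that assembly is rationally surjective.

* **The assembly map.** The map $\beta$ is bijective for Lafforgue's class of groups [La] and for colimits of hyperbolic groups [BEL]. It is rationally injective whenever the Baum–Connes map is, for example under embeddability hypotheses [STY, TY]. For arbitrary groups, it was known not to kill classes detected by products of cohomology classes of degree at most $2$ [HS]. The reduced Baum–Connes map is not rationally injective in general [O3].

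### New results

Let $G$ act by conjugation on the set $G_{\rm fin}$ of its elements of finite order, and put
$$\mathcal H_k(G)=H_k(G;\mathbb C[G_{\rm fin}])\cong\bigoplus_{[g]\in \mathrm{FC}(G)}H_k(C_G(g);\mathbb C).$$

**Theorem A.** *For every discrete group $G$ and $i\in\{0,1\}$ there is a linear map, natural in $G$,*
$$\mathrm{Ch}:K_i(\ell^1G)\otimes\mathbb C\longrightarrow\bigoplus_{k\equiv i\ (2)}\mathcal H_k(G),$$
*with the following properties.*

(a) *For $i=0$, its component in $\mathcal H_0(G)=\bigoplus_{\mathrm{FC}(G)}\mathbb C$ is $HS^1$.*

(b) *The composite $\mathrm{Ch}\circ(\beta\otimes\mathbb C)$ is an isomorphism.*

(c) *Let $L$ be any length function and $x\in K_i(\ell^1G)\otimes\mathbb C$. There is a finite set $\mathcal F\subset\mathrm{FC}(G)$ such that every $\mathrm{ch}_k(x)\in HC_k(\mathcal S_L(G))$ is represented by a cycle supported on tuples whose product has its class in $\mathcal F$. If $\mathrm{Ch}(x)=0$, then $\mathrm{ch}_k(x)=0$ for all $k$.*

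**Corollary B.** *For every discrete group:*

1. *The Bost assembly map is rationally injective.*
2. *The ℓ¹ stronger Bass conjecture holds.*
3. *Every class in $K_*(\ell^1G)$ has the same Connes–Chern characters, in all degrees, as a class in the image of $\beta\otimes\mathbb C$.*

Indeed, (b) gives $K_i(\ell^1G)\otimes\mathbb C=\operatorname{im}(\beta\otimes\mathbb C)\oplus\ker\mathrm{Ch}$, and (c) gives the rest.

Part 3 says that the hypothesis of [BCM] always holds as far as cyclic homology can detect. The theorem of [O1] is the degree-zero statement (a), and is not used in the proof. Theorem A also lets every class in $H^*(G;\mathbb C)$ pair with $K_*(\ell^1G)$, with no growth condition. I do not prove that $\beta$ is surjective, and I make no claim about $C^*$-algebras or the Novikov conjecture.

### Method and credit

We view cyclic cochains as circle-equivariant differential forms on step paths in $G$, as in [GJP]. We then apply the exponential localization argument of equivariant cohomology [BGV, Ch. 7].

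Several ingredients appear in [O1]: exponentially decaying idempotents, forms on twisted step paths, smooth selection of centres, telescoping over time scales, and an estimate for an ordered kernel. There they are used to exclude conjugacy classes.

The main new step is Theorem 4.1. It works in all dimensions at once and also at the surviving classes, including the identity. It replaces the constant form $1$ by a cohomologous form whose support maps to a finite complex. A group cocycle of arbitrary growth is bounded on that complex.

## 2. Chains, paths and forms

Both sides of $\beta$, and $\mathcal H_*(G)$, are colimits over the finitely generated subgroups of $G$. Since $\mathrm{Ch}$ will be natural, it suffices to treat finitely generated groups. Every length function on such a group is dominated by a multiple of word length, so in (c) it suffices to treat word length. We take $i=0$ until Section 8.

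Let $|\cdot|$ be a word length, multiplied by a constant so large that
$$\sum_{y\in G}e^{-|y|/2}\le2. \tag{1}$$
Put $\varrho(x,y)=|x^{-1}y|$.

### Chains

Let $\Omega_0=\mathbb CG$ and $\Omega_n=(\mathbb CG)^+\otimes(\mathbb CG)^{\otimes n}$, where $+$ adjoins a new unit $*$. We use the usual operators $b$ and $B$. A basis of $\Omega_n$ consists of the *words* $(g_0,\dots,g_n)$ and, for $n\ge1$, the *augmented words* $(*,g_1,\dots,g_n)$. Put $l_i=1+|g_i|$ and $l(w)=\sum l_i$, ignoring $*$.

Let $z=(z_n)$, where $z_n$ is a possibly infinite combination of basis elements of $\Omega_n$. For $a>0$ and $K\ge1$, say that $z$ has *type $(a,K)$* if
$$\sum_w|z_n(w)|e^{a\,l(w)}\le C_zK^n\lfloor n/2\rfloor!\qquad(n\ge 0). \tag{2}$$

Let $\ell^1_aG$ be the convolution algebra with weight $e^{a|g|}$. The Banach direct limit of these algebras as $a\downarrow0$ is $\ell^1G$. By continuity of $K$-theory, $K_0(\ell^1G)=\operatorname{colim}K_0(\ell^1_aG)$. Allowing trace-class operators as coefficients does not change these groups.

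Represent a class as $[\mathbf e]-[\mathbf e_0]$, where $\mathbf e$ is an idempotent matrix over the unitization with scalar part $\mathbf e_0$. Its Chern cycle is
$$z(\mathbf e)=\operatorname{tr}(\mathbf e-\mathbf e_0)+\sum_{j\ge1}(-1)^j\frac{(2j)!}{j!}\operatorname{tr}\big((\mathbf e-\tfrac12)\otimes(\mathbf e-\mathbf e_0)^{\otimes2j}\big).$$
It satisfies $(b+B)z(\mathbf e)=0$, and it has type $(a,K)$ for some $K$.

Along a smooth path of idempotents, $z(\mathbf e)$ changes by $(b+B)z'$. Here $z'$ is obtained by inserting $(2\mathbf e-1)\dot{\mathbf e}$ into the tensors above and integrating [GS]. Thus $z'$ has type $(a,K')$ for some $K'$.

### Paths

Words $w=(g_0,\dots,g_n)$ correspond bijectively to $G$-orbits of tuples $(g;x_0,\dots,x_n)$, where $G$ acts by conjugation on $g$ and by left multiplication on the $x_i$. The correspondence is
$$x_{i+n+1}=gx_i\quad(i\in\mathbb Z),\qquad g_i=x_{i-1}^{-1}x_i.$$
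The *twist* $g$ is conjugate to $g_0\cdots g_n$. The operator $b$ becomes the alternating sum of the deletions of the $x_i$. In particular, the words with twist of finite order span a complex $(C_*,b)$ whose homology is $\mathcal H_*(G)$.

The *cell* of $w$ is
$$P_w=\{(s_0,\dots,s_n)\in\mathbb R^{n+1}: s_0\le\dots\le s_n\le s_0+1\}.$$
Put $s_{i+n+1}=s_i+1$ and $t_i=s_{i+1}-s_i$. A point of $P_w$ defines a path
$$\gamma(s)=x_i\quad(s_i\le s<s_{i+1}),\qquad \gamma(s+1)=g\gamma(s).$$
The vector field $X=-\sum_i\partial/\partial s_i$ generates the time translations $\gamma\mapsto\gamma(\cdot+u)$.

A *form* is a family of smooth translation-invariant differential forms on the cells, possibly of mixed degree, compatible with two identifications:

* the cyclic relabelling $i\mapsto i+1$;
* the identification of the face $t_i=0$ with the cell obtained by deleting $(x_i,s_i)$.

Compatibility is automatic for $G$-invariant expressions in $\gamma$. The operator $D=d+\iota_X$ is an odd derivation on forms, and $D^2=0$.

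Define $I(\omega)(w)$ as the integral of $\omega$ over the simplex $\{s_0=0\}\subset P_w$, oriented by $dt_1\cdots dt_n=(-1)^nds_1\cdots ds_n$. For $(*,g_1,\dots,g_n)$, integrate over $\{0\le s_1\le\dots\le s_n\le1\}\subset P_{(g_1,\dots,g_n)}$, oriented by $(-1)^nds_1\cdots ds_n$. Then
$$I(d\omega)=I(\omega)\circ b,\qquad I(\iota_X\omega)=I(\omega)\circ B. \tag{3}$$

The first identity is Stokes' theorem. For the second, carry the $n+1$ simplices of $Bw$ into $P_w$ by cyclic relabelling. The signs in $B$ are the signs of these relabellings. The simplices therefore fill $\{0\le s_n\le1\}$, with orientation $(-1)^{n+1}ds_0\cdots ds_n$. This set is a fundamental domain for integer translations, and so is $\{0\le s_0\le1\}$. Integration over the latter gives $I(\iota_X\omega)(w)$. On augmented words both sides of the second identity vanish.

### Norms

For $N\ge1$, give the covectors on $P_w$ the Euclidean norm
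$$\Big\|\sum\lambda_i\,ds_i\Big\|_N=N\Big(\frac1{n+1}\sum_{i=0}^n\frac{|\lambda_i|^2}{l_i^2}\Big)^{1/2}.$$
On each exterior power use the mass norm: the infimum of $\sum_j\prod_r\|\lambda_{j,r}\|_N$ over all decompositions $\sum_j\lambda_{j,1}\wedge\dots\wedge\lambda_{j,k}$. Use the absolute value in degree $0$, and sum over degrees. The resulting norm is submultiplicative and increases with $N$.

Call $\omega$ *$N$-tame* if $\|\omega\|_N\le Ce^{l(w)/N}$ at every point of every cell, for a single constant $C$. A product of $j$ forms that are $jN$-tame is $N$-tame.

**Lemma 2.1.** *Let $z$ have type $(a,K)$, and let $\omega$ be $N$-tame with $N\ge16K/a$. Then*
$$\langle\omega,z\rangle=\sum_nI(\omega)(z_n)$$
*converges absolutely, and its $n$th term is $O(C_z2^{-n})$. If $D\omega$ is also $N$-tame, then $\langle D\omega,z\rangle=\langle\omega,(b+B)z\rangle$.*

*Proof.* By Hadamard's inequality, the mass norm bounds each coefficient in an orthonormal basis. The simplex has volume $1/n!$, so
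$$|I(\omega)(w)|\le Ce^{l(w)/N}\,\frac{(n+1)^{n/2}}{N^n\,n!}\prod_il_i .$$
We have $l_i\le(2/a)e^{al_i/2}$ and $(n+1)^{n/2}\lfloor n/2\rfloor!\le4^nn!$. Hence the $n$th term is $O\big(C_z(8K/aN)^n\big)$.

The last assertion follows from (3). The rearrangement is allowed because $b$ and $B$ have at most $n+1$ terms and do not increase $l$. ∎

## 3. Two one-forms

Fix $N\ge1$ and an even integer $M\ge8$. Write $\|\cdot\|$ for $\|\cdot\|_N$, and extend $\varrho$ bilinearly to measures.

### Gibbs measures

For a finitely supported probability measure $\mu$ on $G$, put
$$r(\mu)=\min_y\varrho(y,\mu),\qquad Z(\mu)=\sum_ye^{-\varrho(y,\mu)},$$
$$\Phi(\mu)=-\log Z(\mu),\qquad \pi_\mu(y)=e^{-\varrho(y,\mu)}/Z(\mu).$$
Jensen's inequality and (1) give $\sum_ye^{-\varrho(y,\mu)/2}\le2$. Hence $e^{-r}\le Z\le2e^{-r/2}$. A second use of Jensen's inequality gives $e^{\varrho(\pi_\mu,\mu)/2}\le2/Z\le2e^r$. Therefore
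$$\tfrac12r(\mu)-1\le\Phi(\mu)\le r(\mu),\qquad \varrho(\pi_\mu,\mu)\le2r(\mu)+2. \tag{4}$$

On the measures supported in a fixed finite set, $\mu\mapsto\pi_\mu\in\ell^1G$ is smooth. This is because the functions $\varrho(\cdot,y)-|y|$ are bounded on that set, uniformly in $y$.

Fix a smooth probability density $\varphi\le2$ supported in $(0,1)$. For $0<v\le1$ put
$$\mu_{s,v}=\int\varphi(u)\,\delta_{\gamma(s+vu)}\,du,\qquad \nu_{s,v}=\int u\varphi(u)\,\delta_{\gamma(s+vu)}\,du,\qquad\pi_{s,v}=\pi_{\mu_{s,v}}.$$
These depend smoothly on $s$, $v$ and the point of the cell. Differentiating the kernels gives $\partial_v\mu_{s,v}=\partial_s\nu_{s,v}$. The field $X$ acts on them as $\partial_s$.

For a function $f$ on $G$,
$$d\,\mu_{s,v}(f)=\sum_{j\in\mathbb Z}\frac1v\,\varphi\Big(\frac{s_j-s}v\Big)\big(f(x_{j-1})-f(x_j)\big)\,ds_j,$$
and similarly for $\nu_{s,v}$. Let $\kappa_v(s)$ be $2N/v$ times the square root of the proportion of indices $i\in\{0,\dots,n\}$ with $s_i\in(s,s+v)+\mathbb Z$. Since $\varrho(y,\cdot)$ is 1-Lipschitz,
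$$\|d\varrho(y,\mu_{s,v})\|,\ \|d\varrho(y,\nu_{s,v})\|\le\kappa_v(s),\qquad\int_0^1\kappa_v(s)^2\,ds=\frac{4N^2}v. \tag{5}$$
Also $d\pi(y)=-\pi(y)\big(d\varrho(y,\mu)-\sum_{y'}\pi(y')\,d\varrho(y',\mu)\big)$, so
$$\sum_y\|d\pi_{s,v}(y)\|\le2\kappa_v(s). \tag{6}$$

### The first form

This form detects paths that spread out within time $v$. Put
$$A_v=\int_{v/M^4}^v\int_0^1\sum_y\pi_{s,u}(y)\,d\varrho(y,\nu_{s,u})\;ds\,du,\qquad \Delta_v=\int_0^1r(\mu_{s,v})\,ds.$$
Here $s$ and $u$ are integration parameters. The integrands are 1-periodic in $s$, so $A_v$ and $\Delta_v$ are translation invariant.

**Lemma 3.1.** *We have*
$$\|A_v\|\le4N,\qquad\|dA_v\|\le32N^2\log M,\qquad\iota_XA_v\ge\tfrac12\Delta_v-1-\frac{v\,l(w)}{M^4}.$$

*Proof.* By (5), $\|A_v\|\le\int_0^12Nu^{-1/2}du=4N$. By (5) and (6), $\|dA_v\|\le\int_{v/M^4}^v8N^2u^{-1}du=32N^2\log M$.

Since $X\nu_{s,u}=\partial_u\mu_{s,u}$, the contraction of the integrand with $X$ is $\partial_u\Phi(\mu_{s,u})$. Thus
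$$\iota_XA_v=\int_0^1\big(\Phi(\mu_{s,v})-\Phi(\mu_{s,v/M^4})\big)\,ds.$$
The number $r(\mu_{s,u})$ is at most the total length of the jumps in $(s,s+u)$, so $\int_0^1r(\mu_{s,u})\,ds\le u\,l(w)$. Now apply (4). ∎

### The second form

This form detects motion of the averaged path. Put $k_x(y)=e^{-\varrho(x,y)/M}$. By (1), $\|k_x\|_{\ell^M}\le2$.

The Mazur map
$$\Xi:\ell^M(G)\setminus\{0\}\to\ell^2(G),\qquad \Xi(f)=f^{M/2}\,\|f\|_{\ell^M}^{1-M/2},$$
between real sequence spaces is smooth and preserves norms. By Hölder's inequality its derivative has norm at most $M$. Define
$$\xi_s=\Xi\Big(\sum_x\pi_{s,v}(x)k_x\Big).$$
Then $\xi_{s+1}=g\xi_s$ and $\|\xi_s\|_2\le2$. By the chain rule,
$$d\xi_s=\sum_ya_{s,y}\,d\pi_{s,v}(y),\qquad a_{s,y}\in\ell^2(G),\quad\|a_{s,y}\|_2\le2M. \tag{7}$$
Put
$$Q_v=\int_0^1\int_s^\infty e^{s-s'}\langle\xi_{s'},d\xi_s\rangle\;ds'\,ds.$$
The inner integral is 1-periodic in $s$, so $Q_v$ is translation invariant.

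**Lemma 3.2.** *We have $\|Q_v\|\le16MN/\sqrt v$, and*
$$\iota_XQ_v=\frac12\int_0^\infty e^{-u}\int_0^1\|\xi_{s+u}-\xi_s\|_2^2\,ds\,du, \tag{8}$$
$$\|\exp(-\tau\,dQ_v)\|\le\exp\big(48MN\sqrt{\tau/v}\big)\qquad(\tau\ge0). \tag{9}$$

*Proof.* The first bound follows from (5)–(7).

Let $c(u)=\int_0^1\langle\xi_{s+u},\xi_s\rangle\,ds$. The integrand is periodic in $s$, so $c'(u)=-\int_0^1\langle\xi_{s+u},\partial_s\xi_s\rangle\,ds$. Hence
$$\iota_XQ_v=-\int_0^\infty e^{-u}c'(u)\,du=\int_0^\infty e^{-u}\big(c(0)-c(u)\big)\,du,$$
which is (8).

For (9) we use the time-ordered Gram inequality of Pedra and Salmhofer [PS]. For vectors $a_j,a'_i$ in a Hilbert space and real numbers $u_j,u'_i$, with $1\le i,j\le k$,
$$\big|\det\big(1_{u_j<u'_i}\langle a'_i,a_j\rangle\big)\big|\le\prod_i\|a_i\|_2\|a'_i\|_2. \tag{10}$$
To see this, start with $1$ in the Hilbert exterior algebra. In chronological order, multiply by $a_j$ at time $u_j$ and contract with $a'_i$ at time $u'_i$. In case of ties, contract first. The resulting scalar is the determinant up to sign, and each operation has norm at most that of its vector.

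By (7),
$$dQ_v=\int_0^1\!\!\int_0^\infty\sum_{y,y'}1_{s<s'}\big\langle e^{-s'}a_{s',y'},\,e^sa_{s,y}\big\rangle\,d\pi_{s',v}(y')\wedge d\pi_{s,v}(y)\;ds'\,ds.$$
In $(dQ_v)^k$, antisymmetrize over the $k$ variables $(s,y)$. This replaces the product of the $k$ scalar kernels by $1/k!$ times a determinant of the form (10).

By (5) and (6), both $\int_0^1e^s\,4M\kappa_v(s)\,ds$ and $\int_0^\infty e^{-s}\,4M\kappa_v(s)\,ds$ are at most $\Lambda=24MN/\sqrt v$. So $\|(dQ_v)^k\|\le\Lambda^{2k}/k!$. Finally,
$$\sum_k\frac{\tau^k\Lambda^{2k}}{(k!)^2}\le e^{2\Lambda\sqrt\tau}.\qquad∎$$

### Paths detected by neither form

Fix a smooth probability density $\psi$ supported in $[0,30]$ with $\int|\psi'|\le1/10$. For $R\ge1$ put
$$q_y(s)=\int\psi(u)\Big(1-\frac{\varrho(\gamma(s+u),y)}R\Big)_+du.$$

**Lemma 3.3.** *There are absolute constants $\delta>0$ and $C_1$ with the following property. Let $R\ge C_1M$ and $0<v\le 1$. If a path satisfies $\Delta_v\le\delta M$ and $\iota_XQ_v\le\delta$, then for every $s$ there is $y$ with $q_y(s)\ge0.8$.*

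*Proof.* By translation invariance it suffices to find $y$ with $q_y(0)\ge0.8$. In this proof $C$ denotes absolute constants.

Call $s$ *good* if $r(\mu_{s,v})\le M/4$. For good $s$, choose $c_s\in G$ with $\varrho(c_s,\mu_{s,v})\le M/4$. By (4), $\varrho(c_s,\pi_{s,v})\le3M/4+2\le M$. Put $f=\sum_x\pi_{s,v}(x)k_x$. Jensen's inequality gives $f(c_s)\ge1/e$, so $\|\xi_s\|_2\ge1/e$.

Let $O$ be the complement of the ball of radius $100M$ about $c_s$. The points farther than $50M$ from $c_s$ have $\pi_{s,v}$-mass at most $1/50$. For the remaining points $x$, (1) gives $\|1_Ok_x\|_{\ell^M}\le2e^{-25}$. Thus
$$\|1_O\xi_s\|_2\le\|1_Of\|_{\ell^M}\le\tfrac2{50}+2e^{-25}<\tfrac1{20}.$$
If two good times $s,s'$ have disjoint balls, it follows that $\|\xi_s-\xi_{s'}\|_2\ge1/e-1/10>1/5$. So for good times,
$$\|\xi_s-\xi_{s'}\|_2\le\tfrac15\quad\Longrightarrow\quad\varrho(c_s,c_{s'})\le200M.$$

Let $J=[-1,30]$. The times in $J$ that are not good have measure at most $C\delta$. By (8), $\iint_{J^2}\|\xi_s-\xi_{s'}\|_2^2\le C\delta$. If $\delta$ is small, there is therefore a good $s'$ with $\int_J\|\xi_s-\xi_{s'}\|_2^2\,ds\le C\delta$.

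Put $y=c_{s'}$. Then $\varrho(y,\mu_{s,v})\le201M$ for all $s\in J$ outside a set of measure $C\delta$. With $F=\min(1,\varrho(\cdot,y)/R)$ we obtain
$$1-q_y(0)\le\int_0^{30}F(\gamma(u))\,du\le\int_J\mu_{s,v}(F)\,ds\le C\delta+CM/R.$$
This is at most $0.2$ for suitable $\delta$ and $C_1$. ∎

## 4. Localization

The functions $q_y$ satisfy
$$|q_y(s)-q_y(s')|\le|s-s'|/10,\qquad q_{gy}(s+1)=q_y(s),\qquad\|dq_y(s)\|\le2N.$$
The last bound uses $\sum_{j\in\mathbb Z}\psi(u+j)\le 2$. If $q_y(s)+q_{y'}(s)>1$, then some point of $\gamma$ is within $R$ of both $y$ and $y'$. Consequently
$$q_y(s)\ge0.7,\quad q_{y'}(s')\ge0.7,\quad|s-s'|\le1\quad\Longrightarrow\quad\varrho(y,y')\le2R. \tag{11}$$

Let $Y$ be the set of $y$ such that $q_y(s)\ge0.7$ for some $s\in[0,1]$. By (11),
$$\operatorname{diam}Y\le2R,\qquad|y^{-1}gy|\le2R\quad(y\in Y). \tag{12}$$
In particular $|Y|\le n_R$, the cardinality of a ball of radius $2R$.

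Fix a smooth nondecreasing function $h$ that equals $0$ on $(-\infty,0.7]$ and $1$ on $[0.8,\infty)$. Put
$$m=\int_0^1\sum_yh(q_y(s))\,ds.$$
This is a smooth invariant function, and $\|dm\|$ is bounded uniformly over all cells.

Let $\mathcal F_R$ be the finite set of classes in $\mathrm{FC}(G)$ that contain an element of length at most $2R$.

**Theorem 4.1.** *For every $N\ge1$ and all sufficiently large $R$, there are an even $N$-tame form $\eta$ and an odd $N$-tame form $\zeta$ such that:*

(i) *$1=\eta+D\zeta$, and hence $D\eta=0$;*

(ii) *$\eta$ vanishes unless $[g]\in\mathcal F_R$ and $m\ge1/4$;*

(iii) *$\eta=1$ on every cell with $\operatorname{diam}\{x_i:i\in\mathbb Z\}\le R/5$.*

*Proof.* Choose an even $M\ge\max(8,N)$ so large that
$$\tfrac12\delta M^4-M^3-2M^3(32N^2\log M+48N)\ge1, \tag{13}$$
and let $R\ge C_1M$.

*Step 1: a primitive of $1$ on $U=\{m<1\}$.* Put $\alpha_0=0$ and
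$$\alpha_j=j\big(M^3A_{1/j}+M^4Q_{1/j}\big)\qquad(j=1,2,\dots).$$
Define $\alpha_t$ for real $t\ge0$ by linear interpolation.

The conclusion of Lemma 3.3 implies $m\ge1$. So at each point of $U$, and for each $v$, either $\Delta_v>\delta M$ or $\iota_XQ_v>\delta$. Both quantities are nonnegative. Lemma 3.1 now gives, on $U$,
$$\iota_X\alpha_t\ge t\big(\tfrac12\delta M^4-M^3\big)-l(w)/M. \tag{14}$$

Two-forms commute. For $j\le t\le j+1$, we can therefore factor $\exp(-d\alpha_t)$ into four exponentials and apply Lemmas 3.1 and 3.2. This gives
$$\|\exp(-d\alpha_t)\|\le\exp\big((2t+1)M^3(32N^2\log M+48N)\big).$$
By (13) and (14), $\|\exp(-D\alpha_t)\|\le Ce^{l(w)/N-t}$ on $U$. Also $\|\dot\alpha_t\|\le C(1+t)^{3/2}$. Hence
$$\zeta_0=\int_0^\infty\dot\alpha_t\,\exp(-D\alpha_t)\,dt$$
converges on $U$ and satisfies $\|\zeta_0\|\le Ce^{l(w)/N}$.

On a fixed cell, every derivative of $\alpha_t$ grows at most polynomially in $t$. Indeed, $\pi$ and $\xi$ are smooth functions of a measure in a fixed compact simplex, up to translation by powers of $g$, and the derivatives of $\mu_{s,v}$ and $\nu_{s,v}$ are polynomially bounded in $1/v$. By (14), the integral therefore converges locally with all derivatives. So $\zeta_0$ is smooth, and
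$$D\zeta_0=-\int_0^\infty\partial_t\exp(-D\alpha_t)\,dt=1.$$

*Step 2: cutting off.* Let $\chi$ be a smooth function of $m$ that equals $0$ for $m\le1/4$ and $1$ for $m\ge1/2$. Put
$$\zeta_1=(1-\chi)\zeta_0,\qquad \eta_1=1-D\zeta_1=\chi+d\chi\wedge\zeta_0.$$
These forms are defined everywhere and are $N$-tame. The form $\eta_1$ vanishes for $m<1/4$ and equals $1$ for $m\ge1$.

On words whose twist has finite order, take $\eta=\eta_1$ and $\zeta=\zeta_1$. Then (ii) follows from (12). On a cell as in (iii), $g$ has finite order and $q_{x_0}\ge0.8$ everywhere. So $m\ge1$ there, and (iii) holds.

*Step 3: twists of infinite order.* Faces and relabellings preserve the class of the twist, so these words can be treated separately. Put
$$m_y=\int_{\mathbb R}h(q_y(s))\,ds,\qquad m'_y=\int_{\mathbb R}s\,h(q_y(s))\,ds.$$
At a given path, these functions and their differentials vanish unless $y\in\langle g\rangle Y$.

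Suppose that $y\in Y$ and $q_y(s)\ge0.7$, and put $j=\lfloor s\rfloor$. Then $g^{-j}y\in Y$, so $|(y^{-1}gy)^j|\le2R$. By (12), $y^{-1}gy$ lies in a fixed finite set of elements of infinite order. Hence $|s|$ is bounded in terms of $G$ and $R$. It follows that $m_y$, $m'_y$, $\|dm_y\|$ and $\|dm'_y\|$ are uniformly bounded for $y\in Y$.

We have $m_{gy}=m_y$, $m'_{gy}=m'_y+m_y$, $Xm_y=0$ and $Xm'_y=-m_y$. So on $\{m>0\}$ the one-form
$$\vartheta=\frac{\sum_{y\in\langle g\rangle\backslash G}(m'_y\,dm_y-m_y\,dm'_y)}{\sum_{y\in\langle g\rangle\backslash G}m_y^2}$$
is well defined and invariant, and $\iota_X\vartheta=1$.

Since $\sum_{\langle g\rangle\backslash G}m_y=m$, the denominator is at least $m^2/n_R$. Thus $\|\vartheta\|$ and $\|d\vartheta\|$ are uniformly bounded on $\{m\ge1/4\}$. At each point $d\vartheta$ involves at most $2n_R$ covectors, so $(d\vartheta)^{n_R+1}=0$. Therefore
$$\zeta_2=\vartheta\sum_{j=0}^{n_R}(-d\vartheta)^j$$
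is bounded on $\{m\ge1/4\}$ and satisfies $D\zeta_2=1$. On these words take $\eta=0$ and $\zeta=\zeta_1+\eta_1\zeta_2$. ∎

## 5. The map Ch and the proof of (a)

By a *centre* we mean a smooth, $G$-equivariant, translation-invariant assignment of a finitely supported probability measure $p$ on $G$ to each path in an invariant open set of paths with twists of finite order. A centre gives forms with values in $C_k$:
$$\omega_k(p)=\sum_{y_0,\dots,y_k}(g;y_0,\dots,y_k)\;p(y_0)\,dp(y_1)\wedge\dots\wedge dp(y_k).$$
Since $Xp=0$, $\sum p(y)=1$ and $\sum dp(y)=0$, we have
$$\iota_X\omega_k(p)=0,\qquad d\omega_k(p)=b\,\omega_{k+1}(p).$$

For two centres $p,p'$, let $\sigma_k$ be the integral of $\omega_k((1-u)p+up')$ along the fibre $u\in[0,1]$. Then
$$\omega_k(p')-\omega_k(p)=d\sigma_k+b\,\sigma_{k+1},\qquad\iota_X\sigma_k=0. \tag{15}$$

Let $z$ be an even cycle of type $(a,K)$. Let $\eta'$ be an even $D$-closed form supported where the centres are defined. Pair $z$ with $D(\eta'\sigma_k)$ and with $D(\zeta\eta'\omega_k(p))$. Whenever Lemma 2.1 applies to the forms involved, this gives
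$$\langle\eta'\omega_k(p'),z\rangle-\langle\eta'\omega_k(p),z\rangle=b\langle\eta'\sigma_{k+1},z\rangle, \tag{16}$$
$$\langle\eta'\omega_k(p),z\rangle-\langle\eta\eta'\omega_k(p),z\rangle=b\langle\zeta\eta'\omega_{k+1}(p),z\rangle. \tag{17}$$

Now take $\eta,\zeta,R$ from Theorem 4.1, with $N$ large in terms of $(a,K)$. On paths with $m>0$ whose twist has finite order $o$, define the centre
$$p(y)=\frac1{o\,m}\int_0^oh(q_y(s))\,ds.$$

The orders that occur are bounded, since $[g]\in\mathcal F_R$. The measure $p$ and its differential are supported in $\langle g\rangle Y$, which has uniformly bounded diameter by (12). Also $\sum_y\|dp(y)\|$ is uniformly bounded on $\{m\ge1/4\}$.

Consequently $\eta\,\omega_k(p)$ is $N$-tame, takes its values in a fixed **finite-dimensional** subspace of $C_k$, and vanishes for large $k$. For even $k$ define
$$\mathrm{Ch}_k(z)=\big[\langle\eta\,\omega_k(p),z\rangle\big]\in\mathcal H_k(G).$$
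The chain in brackets is a cycle, because for $k>0$ its boundary is $\langle D(\eta\,\omega_{k-1}(p)),z\rangle=0$.

**Independence of choices and naturality.** Let $f:G\to G'$ be a homomorphism of finitely generated groups. Let $\eta',\zeta',p'$ be data for $G'$, with parameters $N'$ and $R'$. Pull them back along $\gamma\mapsto f\gamma$. If $f$ is $c$-Lipschitz with $c\ge1$, the pullback of an $N'$-tame form is $(N'/c)$-tame.

For $N$ and $N'$ large in terms of $(a,K,c)$, formulas (17), (16) and (17) show in turn that the following cycles for $G'$ are homologous:
$$\langle\eta\,\omega_k(f_*p),z\rangle,\quad\langle\eta\eta'\omega_k(f_*p),z\rangle,\quad\langle\eta\eta'\omega_k(p'),z\rangle,\quad\langle\eta'\omega_k(p'),z\rangle.$$

We must check that the bounding chains are finite. This is clear in the first and last steps. For the middle step, take $y\in Y$ and $y'\in Y'$. Then $q_y(0)+q'_{y'}(0)>1$. So for some time $u$ we have both $\varrho(\gamma(u),y)<R$ and $\varrho'(f\gamma(u),y')<R'$. Hence the union of the supports of $f_*p$ and $p'$ has uniformly bounded diameter, and $\eta\eta'\sigma_{k+1}$ takes values in a finite-dimensional space.

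The first cycle represents $f_*\mathrm{Ch}_k(z)$, and the last represents $\mathrm{Ch}_k(f_*z)$. This proves naturality. The case $f=\mathrm{id}$ proves independence of all choices.

By Lemma 2.1, $\mathrm{Ch}_k$ vanishes on $(b+B)z'$ for every $z'$ of some type $(a,K')$. Hence $[\mathbf e]-[\mathbf e_0]\mapsto\sum_k\mathrm{Ch}_k(z(\mathbf e))$ defines the natural map $\mathrm{Ch}$.

**Proof of (a).** For any conjugacy class $c$, let $1_c$ be the closed $0$-form that indicates $[g]=c$. By Theorem 4.1(i),
$$HS^1(x)(c)=\langle1_c,z\rangle=\langle\eta1_c,z\rangle,$$
where $z$ is a Chern cycle of $x$. The right side vanishes unless $c\in\mathcal F_R$. For $c\in\mathcal F_R$ it is the coefficient of $c$ in $\mathrm{Ch}_0(x)$. ∎

**A second centre.** When $g$ has finite order, let $\bar x$ be the uniform measure on $\langle g\rangle x$. The occupation measure $\bar\mu=\sum_{i=0}^n t_i\bar x_i$ is a centre. Put $\theta=I(\omega_k(\bar\mu))$ in degree $k$. With tuples expanded multilinearly,
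$$\theta(g;x_0,\dots,x_k)=\sum_{i_0,\dots,i_k}\Big(\int_{\Delta^k}t_{i_0}\,dt_{i_1}\cdots dt_{i_k}\Big)(g;\bar x_{i_0},\dots,\bar x_{i_k}). \tag{18}$$

By (3), $\theta:C_*\to C_*$ is a chain map. It is alternating in the $x_i$, and it is unchanged when any $x_i$ is replaced by $gx_i$. It vanishes on augmented words, because a top-degree form on a cell that is killed by $\iota_X$ is zero.

## 6. Proof of (b)

We use the naturality of assembly, its compatibility with exterior products, and two published results.

**Lück's decomposition** [Lü]. Let $g$ have finite order. Let $\delta_g\in K_0(\mathbb C\langle g\rangle)\otimes\mathbb C$ be the element with Hattori–Stallings trace $g$. Induce $\delta_g\times y$ along the multiplication map $\langle g\rangle\times C_G(g)\to G$. This gives an isomorphism
$$\bigoplus_{[g]\in\mathrm{FC}(G)}K_0(BC_G(g))\otimes\mathbb C\xrightarrow{\ \cong\ }K_0^G(\underline EG)\otimes\mathbb C. \tag{19}$$
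In [Lü] the sum is indexed by conjugacy classes of finite cyclic subgroups, with coefficients the class functions supported on their generators. Over $\mathbb C$ this is (19), since the Weyl group acts freely on the generators.

**The Connes–Moscovici theorem** [CM, §5]. Let $V$ be a closed even-dimensional spin$^c$ manifold, $E$ a vector bundle on $V$, and $f:V\to B\Gamma$ a map. Such cycles generate $K_0(B\Gamma)$. Let $\mathcal D$ be the twisted Dirac operator on the corresponding $\Gamma$-cover.

Choose a smooth odd real function $F$ with limits $\pm1$, such that $1-F^2$ is Schwartz and $\operatorname{supp}\hat F\subset[-1,1]$. Let $F_\pm$ be the two components of $F(\varepsilon\mathcal D)$. Put $S_0=1-F_-F_+$ and $S_1=1-F_+F_-$. For every $\varepsilon>0$, the assembled class $\beta[V,E,f]$ is the index class $[\mathbf e_\varepsilon]-[\mathbf e_0]$, where
$$\mathbf e_\varepsilon=\begin{pmatrix}S_0^2&S_0(1+S_0)F_-\\ S_1F_+&1-S_1^2\end{pmatrix},\qquad\mathbf e_0=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$

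A fundamental domain lets us write $\mathbf e_\varepsilon-\mathbf e_0=\sum_{g\in\Gamma}T_g\,g$, a finite sum with trace-class coefficients. The theorem states that, for an alternating homogeneous cocycle $c$ on $\Gamma$ of even degree $k$,
$$\sum_{g_0\cdots g_k=1}\operatorname{tr}(T_{g_0}\cdots T_{g_k})\,c(g_0,g_0g_1,\dots,g_0\cdots g_k)=a_k\big\langle c,\mathrm{ch}^{\rm top}_k[V,E,f]\big\rangle. \tag{20}$$
Here $a_k\neq0$ is a universal constant, and $\mathrm{ch}^{\rm top}[V,E,f]=f_*(\mathrm{ch}(E)\,\mathrm{Td}(V)\cap[V])$ is the homological Chern character.

**Lemma 6.1.** *Let $\Gamma$ be finitely generated, $H$ a finite cyclic group, and $P\in\mathbb CH$ an idempotent. For the group $H\times\Gamma$, the class $\mathrm{Ch}_k([P]\times\beta[V,E,f])$ is supported at the central elements $(u,1)$, $u\in H$. Its component at $(u,1)$ is*
$$P(u)\,a'_k\,\mathrm{ch}_k^{\rm top}[V,E,f]\in H_k(\Gamma;\mathbb C)=H_k(H\times\Gamma;\mathbb C),$$
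*where $a'_k=(-1)^{k/2}a_k\,k!/(k/2)!$.*

*Proof.* Partition $V$ into finitely many small Borel sets, and lift each to obtain the fundamental domain. Let $\varepsilon$ be small.

The operator $\mathbf e_\varepsilon-\mathbf e_0$ has propagation at most $5\varepsilon$. So $T_g=0$ outside a fixed finite set. Each $T_g$ is a sum of boundedly many compressions of the corresponding operator on $V$. Thus the operator norms of the $T_g$ are bounded, and by Weyl's law their trace norms are $O(\varepsilon^{-\dim V})$.

Let $z^\varepsilon$ be the Chern cycle of $\mathbf e_0+P\otimes(\mathbf e_\varepsilon-\mathbf e_0)$. Estimate one factor of each trace in trace norm and the others in operator norm. This shows that $z^\varepsilon$ has type $(1,K)$, with $K$ independent of $\varepsilon$ and $C_{z^\varepsilon}=O(\varepsilon^{-\dim V})$. We may therefore use the same $N,R,\eta,p$ for all small $\varepsilon$.

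Nontrivial deck transformations move every point by at least a fixed positive distance. So there is $c_0>0$ with the following property. If $n\le c_0/\varepsilon$ and $\operatorname{tr}(T_{g_0}\cdots T_{g_n})\ne0$, then $g_0\cdots g_n=1$ and all partial products lie in a fixed finite set. The same holds for augmented words, since $\mathbf e_0$ has propagation zero.

Hence every word occurring in $z_n^\varepsilon$ with $n\le c_0/\varepsilon$ has twist $(u,1)$ and satisfies $\operatorname{diam}\{x_i:i\in\mathbb Z\}\le R_0$, for a fixed $R_0$. Take $R\ge5R_0$. By Theorem 4.1(iii), $\eta=1$ on these words. There $\eta\,\omega_k(p)$ has pure degree $k$, so Lemma 2.1 gives
$$\langle\eta\,\omega_k(p),z^\varepsilon\rangle=I(\omega_k(p))(z_k^\varepsilon)+O\big(\varepsilon^{-\dim V}2^{-c_0/\varepsilon}\big)$$
in a fixed finite-dimensional space.

Apply (15) to $p$ and $\bar\mu$ on the words of diameter at most $R_0$. By (3),
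$$I(d\sigma_k)(z^\varepsilon_k)=I(\sigma_k)(bz_k^\varepsilon)=-I(\sigma_k)(Bz^\varepsilon_{k-2})=-I(\iota_X\sigma_k)(z^\varepsilon_{k-2})=0.$$
So $I(\omega_k(p))(z_k^\varepsilon)$ differs from $\theta(z_k^\varepsilon)$ by a boundary. The value of any cocycle on $\mathrm{Ch}_k$ is therefore the limit, as $\varepsilon\to0$, of its values on $\theta(z_k^\varepsilon)$. This proves the assertion about the support.

Now pull $c$ back to $H\times\Gamma$ and place it at the twist $(u,1)$. By (18), its value on $\theta((u,1);x_0,\dots,x_k)$ is $c(x_0,\dots,x_k)$. Summing over the $H$-coordinates of the letters gives the factor $P^{k+1}(u)=P(u)$. The formula now follows from (20). ∎

Apply Lemma 6.1 with $V$ connected, $\Gamma=\pi_1V$ and $H=\langle g\rangle$, and write $\delta_g$ as a linear combination of classes of idempotents. By naturality, the composite of (19) with $\mathrm{Ch}\circ\beta$ is the direct sum of the maps
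$$\sum_ka'_k\,\mathrm{ch}^{\rm top}_k:K_0(BC_G(g))\otimes\mathbb C\longrightarrow\bigoplus_{k\text{ even}}H_k(C_G(g);\mathbb C).$$
Each is an isomorphism, because $\mathrm{ch}^{\rm top}$ is one and all $a'_k\ne0$. This proves (b). ∎

## 7. Proof of (c)

Put $\mathcal S=\mathcal S_{|\cdot|}(G)$. Its continuous Hochschild complex consists of the combinations of words for which all the seminorms $\sum_w|z(w)|\,l(w)^r$ are finite. Its cyclic homology is computed by the quotient $C^\lambda_*$ by signed cyclic permutations. Homology is taken modulo boundaries, not their closure.

Let $z$ be a Chern cycle of $x$, and let $k$ be even. Up to a nonzero constant, $\mathrm{ch}_k(x)$ is represented by the image of $z_k$ in $C^\lambda_k$, with augmented words discarded. Take $\eta,\zeta,p$ with $N$ large, and put $\mathcal F=\mathcal F_R$.

We will use forms with values in these complexes. Call such a form *polynomially bounded* if, for each $r$, the sum of the norms of its components, weighted by $l^r$, is at most a polynomial in $l(w)$ on $P_w$. A polynomial in $l(w)$ is absorbed by any exponential $e^{\epsilon l(w)}$. So Lemma 2.1 applies to the product of such a form with $\eta$ or $\zeta$ in every seminorm, with a single value of $N$.

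**Step 1: finite support.** Use Whitney's elementary forms to define
$$W_k=k!\sum_{0\le j_0<\dots<j_k\le n}(g;x_{j_0},\dots,x_{j_k})\sum_{r=0}^k(-1)^rt_{j_r}\,dt_{j_0}\cdots\widehat{dt_{j_r}}\cdots dt_{j_k},$$
with values in $C_k^\lambda$.

Terms containing the index $j$ vanish on the face $t_j=0$. A cyclic permutation changes both the tuple and its Whitney form by the sign $(-1)^k$. So $W_k$ is a form in our sense. It is polynomially bounded, and $\iota_XW_k=0$. The usual identities for Whitney forms give $dW_k=bW_{k+1}$ and show that $\langle W_k,z\rangle$ is the image of $z_k$ in $C^\lambda_k$.

Pairing $D(\zeta W_k)$ with $z$ gives
$$\langle W_k,z\rangle=\langle\eta W_k,z\rangle+b\langle\zeta W_{k+1},z\rangle.$$
The first term on the right is supported on twists in $\mathcal F$. This proves the first assertion of (c).

**Step 2: a left inverse.** Let $HH_*^{\mathcal F}$ and $HC_*^{\mathcal F}$ be the summands of the Hochschild and cyclic homology of $\mathcal S$ with twists in $\mathcal F$. Let $j:HH_k^{\mathcal F}\to HC_k^{\mathcal F}$ be the natural map.

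The orders of these twists are bounded. So for a word $w=(g;x_0,\dots,x_k)$, the set $\langle g\rangle\{x_0,\dots,x_k\}$ has diameter $O(l(w))$. Hence $\theta$ is continuous. By its symmetry properties it factors through $C^\lambda_*$, and it induces $\bar\theta:HC_k^{\mathcal F}\to HH_k^{\mathcal F}$.

There is an equivariant chain homotopy $\mathsf h$ between $\theta$ and the identity. Define it inductively on tuples by prefixing the vertex $x_0$ to
$$(\theta-1-\mathsf hb)(g;x_0,\dots,x_k).$$
The result involves only points of $\langle g\rangle\{x_0,\dots,x_k\}$, and the sum of the absolute values of its coefficients is bounded in terms of $k$. So $\mathsf h$ is continuous too. Thus $\bar\theta\circ j=\mathrm{id}$.

**Step 3: vanishing.** The forms $1_{\mathcal F}\,\omega_k(\bar\mu)$ are polynomially bounded. On the support of $\eta$, so are the forms $\sigma_k$ comparing $\bar\mu$ with $p$, because $\operatorname{supp}p$ lies within $R$ of the path. By (17) and (16), the cycles
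$$\langle1_{\mathcal F}\,\omega_k(\bar\mu),z\rangle,\qquad\langle\eta\,\omega_k(\bar\mu),z\rangle,\qquad\langle\eta\,\omega_k(p),z\rangle$$
are homologous in the Hochschild complex of $\mathcal S$. The first represents $\bar\theta\,\mathrm{ch}_k(x)$ up to a nonzero constant. The last represents the image of $\mathrm{Ch}_k(x)$.

Suppose that $\mathrm{Ch}(x)=0$. Then $\bar\theta\,\mathrm{ch}_k(x)=0$ for all even $k$. We show that $\mathrm{ch}_k(x)=0$ by induction on $k$. The class $S\,\mathrm{ch}_k(x)$ is zero for $k=0$, and otherwise it is a multiple of $\mathrm{ch}_{k-2}(x)=0$. By Connes' exact sequence [C], $\mathrm{ch}_k(x)=j(y)$ for some $y\in HH_k^{\mathcal F}$. Then $y=\bar\theta j(y)=0$. ∎

## 8. Odd degrees

Let $u$ generate $\mathbb Z$, and let $\mathrm{pr}:G\times\mathbb Z\to G$ be the projection. Product with the fundamental class of the circle makes two identifications:

* $K_1^G(\underline EG)$ is the kernel of $\mathrm{pr}_*$ on $K_0^{G\times\mathbb Z}(\underline EG\times\mathbb R)$;
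* $\mathcal H_k(G)$ is the kernel of $\mathrm{pr}_*$ on $\mathcal H_{k+1}(G\times\mathbb Z)$.

For $x\in K_1(\ell^1G)\otimes\mathbb C$, the class $x\times[u]\in K_0(\ell^1(G\times\mathbb Z))\otimes\mathbb C$ is killed by $\mathrm{pr}_*$. We can therefore define $\mathrm{Ch}(x)$ by
$$\mathrm{Ch}(x\times[u])=\mathrm{Ch}(x)\times[S^1].$$

The even isomorphisms (b) for $G\times\mathbb Z$ and for $G$ commute with $\mathrm{pr}_*$. So the first restricts to an isomorphism between the kernels. Since $\beta(y\times[S^1])=\pm\beta(y)\times[u]$, this proves (b) for $i=1$.

For (c), note that $\mathcal S(G\times\mathbb Z)=\mathcal S(G)\,\hat\otimes\,C^\infty(S^1)$. The fundamental cyclic 1-cocycle of the circle induces maps
$$HC_{k+1}(\mathcal S(G\times\mathbb Z))\to HC_k(\mathcal S(G))$$
that preserve the conjugacy class in $G$. By the compatibility of the Chern character with suspension [C, ENN], they send $\mathrm{ch}_{k+1}(x\times[u])$ to a nonzero multiple of $\mathrm{ch}_k(x)$. Both assertions of (c) therefore follow from the even case. This completes the proof of Theorem A. ∎
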